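\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}
\newcommand{\vr}{\varrho}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title{Algebraic spiral solutions of 2d compressible Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-dimensional Riemann problem for isentropic gas flow with $1\le\gamma\le2$ is shown to have non-axisymmetric self-similar entropy solutions whose vorticity rolls up into spirals. The spirals fill a subsonic region enclosed by a curved shock, and they wind around a single point of vacuum.
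\end{abstract}

\section{Introduction}

\subsection{Motivation}

Planar isentropic flow of a polytropic gas obeys
\begin{equation}\label{euler}
\rho_t+\dv(\rho\vec v)=0,\qquad(\rho\vec v)_t+\dv(\rho\vec v\otimes\vec v)+\nabla p=0,\qquad p=\rho^\gamma/\gamma,
\end{equation}
with sound speed $c=\rho^{(\gamma-1)/2}$. The case $\gamma=1$ is isothermal flow, and $\gamma=2$ is shallow water. An \emph{entropy solution} is a weak solution that satisfies the local energy inequality.

In the \emph{Riemann problem} the initial data depend only on the polar angle, and one looks for solutions that depend only on $\xi=x/t$. Write $\vec v=U(\xi)$, and let $W=U-\xi$ be the \emph{pseudo-velocity}. Its integral curves are the \emph{pseudo-streamlines}. Where the flow is differentiable,
\begin{equation}\label{ss}
\dv(\rho W)+2\rho=0,\qquad(W\cdot\nabla)U+\rho^{-1}\nabla p=0,
\end{equation}
and the vorticity $\omega=\curl U$ satisfies $\dv(\omega W)+\omega=0$. We call the flow subsonic where $|W|<c$ and supersonic where $|W|>c$.

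Spirals are part of the conjectured picture of this problem given by Zhang and Zheng \cite{ZZ90}, and they are prominent in computations \cite{SCG,LL}. The rigorous examples, also due to Zhang and Zheng \cite{ZZ97,ZZ98,ZZsub}, are axisymmetric. Their particle paths are spirals, but density and vorticity are constant on circles, so nothing rolls up. The global transonic constructions \cite{EL,CF,CCHLW} are for potential flow, which has no vorticity. With vorticity the subsonic region is known to be singular: following a formal argument of Serre \cite{Serre}, Chen, Feldman and Xiang \cite{CFX} proved that in reflection and diffraction problems the velocity is in general not $H^1$ there. We know of no earlier construction of a compressible self-similar flow in which vorticity rolls up.

The incompressible theory is much further along. Elling \cite{E13} obtained algebraic spirals for data of high periodicity. He took pseudo-streamlines as coordinate lines and found that the vorticity is then an explicit power of a Jacobian-type quantity. Later work allows mixed signs \cite{E16}, low or no symmetry \cite{SWZ,Choi25}, and vortex sheets \cite{SWZ2}. Large data with velocity of negative degree are treated in \cite{Choi26,HQSZ}. In \cite{E13} Elling notes that it is unclear whether the structure behind his formula extends to compressible flow.

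There are two evident obstacles. First, \eqref{ss} changes type. Second, in the scaling $x\sim t$ the swirl speed of an incompressible spiral does not decay at the center, so its pressure tends to $-\infty$ like $\log|\xi|$. The pressure of a gas cannot do that. However weak the swirl, the core of a compressible spiral is therefore not a small perturbation of an incompressible one. We show that Elling's structure does extend, and we use it to construct spirals for \eqref{euler}.

\subsection{Main result}

Let $\theta$ be the polar angle and $e_r,e_\theta$ the polar frame. The data are a uniform inflow with a perturbation $f=(f^\rho,f^r,f^\theta)$:
\begin{equation}\label{data}
\rho_{|t=0}=\rho_\infty e^{\eps f^\rho(\theta)},\qquad
\vec v_{|t=0}=\big(u_\infty+\eps f^r(\theta)\big)e_r+\eps f^\theta(\theta)e_\theta .
\end{equation}
We write $a\lesssim b$ for $|a|\le Cb$, and $a\sim b$ for $a\lesssim b\lesssim a$. Here and below $C$ depends only on $\gamma,\rho_\infty,u_\infty$. Fourier coefficients are denoted $\hat f(n)$.

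\begin{theorem}\label{main}
Let $1\le\gamma\le2$, $\rho_\infty>0$ and $u_\infty<0$. There are constants $C_*,\kappa>0$, depending only on these, with the following property. Let $f\in C^\infty(\T;\R^3)$ and $K:=\sum_n(1+|n|)|\hat f(n)|$. Assume:
\begin{enumerate}
\item Net rotation: $f^\theta$ has mean $1$.
\item High periodicity: $f$ is $\frac{2\pi}N$-periodic for some integer $N\ge C_*K^4$.
\end{enumerate}
Then for all sufficiently small $\eps>0$ the problem \eqref{euler}, \eqref{data} has a bounded self-similar entropy solution with these properties.
\begin{enumerate}
\item[(a)] There is one shock, a closed $C^{2,1/2}$ curve around $\xi=0$. Outside it the flow is smooth and supersonic. Inside it, except at $\xi=0$, the flow is subsonic, has $\rho>0$, and is $C^{1,1/2}$ up to the shock.
\item[(b)] The center is a vacuum point. As $\xi\to0$ we have $|U|\sim\eps\sqrt\rho$ and
\[
\rho^{\gamma-2}\sim\eps^2\log\frac1{|\xi|}\quad(\gamma<2),\qquad\qquad
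\log\frac1\rho\sim\eps^2\log\frac1{|\xi|}\quad(\gamma=2).
\]
\item[(c)] The punctured interior is foliated by pseudo-streamlines, labelled by the angle $\phi$ at which they leave the shock. Along each of them $\beta=\theta-\phi$ increases to $\infty$, and
\[
|\xi|\sim\eps\sqrt\rho\,\beta^{-1}\qquad\text{as }\beta\to\infty.
\]
\item[(d)] There is a smooth function $\Omega$ of mean $1$, depending linearly on $f$, such that throughout the punctured interior
\[
\frac{|\xi|\,\omega}{\kappa\eps\sqrt\rho}-\Omega(\phi)\lesssim K^2N^{-1/2}.
\]
\end{enumerate}
Moreover, let $\Omega_*\in C^\infty(\T)$ be any function of mean $1$. For all large $N$ there is an $f$ satisfying the assumptions, with $K$ bounded independently of $N$, for which $\Omega(\phi)=\Omega_*(N\phi)$.
\end{theorem}

\begin{remark}
For $\gamma<2$, (b) and (c) give $|\xi|\sim\eps\beta^{-1}(\eps^2\log\beta)^{-1/(4-2\gamma)}$. This is the hyperbolic spiral of incompressible flow, tightened by a logarithm.
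\end{remark}

\begin{remark}\label{rem:strat}
By (d), the spirals are visible in the vorticity field all the way to the center. Since $\Omega_*$ is arbitrary, the vorticity may be concentrated near thin arms, or it may change sign infinitely often along every ray.
\end{remark}

\begin{remark}\label{rem:H1}
The velocity is continuous inside the shock, and for $\gamma>1$ it is $H^1$ there. The mechanism of \cite{Serre,CFX} is still present, since $\omega^2/\rho$ is not integrable. The vacuum is what reconciles these two facts.
\end{remark}

\begin{remark}
The inflow Mach number is arbitrary, but the swirl is small and, as in \cite{E13,E16}, $N$ is large. The data are smooth in $\theta$, so the four-quadrant data with slip lines of \cite{ZZ90} are not covered. Neither are $\gamma>2$ and non-isentropic flow. We make no claim of uniqueness.
\end{remark}

\subsection{Overview}

For $\eps=0$ a circular shock brings the inflow to rest. This \emph{background solution} is an isentropic version of Noh's flow \cite{Noh}; its linear stability for ideal gases is studied in \cite{Vel}. The change of type happens at the shock, so there is no sonic line.

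Inside the shock we use the coordinates $(T,\phi)$, where $T$ is the flow time along a pseudo-streamline. The two balance laws for mass and vorticity then integrate to
\[
\rho\,d\xi=j(\phi)e^{-2T}dT\,d\phi,\qquad\omega=\rho\,e^Tq(\phi).
\]
Thus $\omega/\sqrt\rho$ is a function of $\phi$ times the power $-\frac12$ of the Jacobian. This is the compressible form of Elling's formula. It suggests taking $v=U/\sqrt\rho$ as the unknown. Although $\rho\to0$, it turns out that $v$ stays close to $\eps e_\theta$ at every scale.

We do not solve the elliptic part in the spiral coordinates, as \cite{E13} does, but in Eulerian ones. What we need from the spirals is that $e^{-T}$ stays close to a fixed multiple of $|\xi|\sqrt\rho$ through infinitely many turns. This follows from an exact identity for the mass under an arc of a pseudo-streamline (Lemma \ref{lem:time}). High periodicity makes the errors small.

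Section \ref{sec:prelim} fixes the function spaces. Section \ref{sec:eq} treats the background and the supersonic region and derives the interior equations. Section \ref{sec:lin} inverts the linearized problem for the pressure and the shock. Separating this problem from the transport of vorticity is a known device for steady transonic shocks \cite{LXY}. Section \ref{sec:coord} studies the pseudo-streamlines. Section \ref{sec:ex} finds a fixed point; a fixed point of a transport map is also used, for incompressible flow, in \cite{HQSZ}. The last three sections verify the equations and the stated properties.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $a^\perp=(-a_2,a_1)$ and $\curl a=\nabla^\perp\cdot a$. Subscripts $r,\theta$ on a vector denote polar components, and $\av g$ is the mean of $g$ over a circle centered at $0$. A scalar or vector field is \emph{symmetric} if it is invariant under rotation by $\vartheta:=2\pi/N$, where $N\ge2$. All unknowns below are symmetric.

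The constants in $\lesssim$ and $\sim$ never depend on $f$, $N$ or $\eps$. The constants in $O(\cdot)$ may depend on $f$ and $N$, but not on $\eps$ or on the point. We choose $\eps$ last.

\subsection{Banach spaces}

The radius $R\in(0,1)$ is fixed in Section \ref{sec:bg}. Let $B=\{|y|<R\}$, $\dot B=\overline B\setminus\{0\}$, $A=\{R/4\le|y|\le R\}$ and $g_\lambda(y)=g(\lambda y)$. With suprema over $0<\lambda\le1$, set
\[
\|g\|_Z=\sup\lambda\|g_\lambda\|_{L^4(A)},\qquad
\|g\|_Y=\|g\|_Z+\sup\lambda^3\|g_\lambda\|_{C^{1/2}(A)},\qquad
[g]=\sup\,[g_\lambda]_{C^{1/2}(A)},
\]
where the last expression uses the H\"older seminorm. Elements of $Z$ have size $1/|y|$ on average, and $Z\subset L^{7/4}(B)$. The weaker weight in $Y$ leaves room for the oscillation across spiral turns. By the inequalities of H\"older and Morrey,
\begin{equation}\label{basic}
\int_{|y|<r}|g|\lesssim r\|g\|_Z,\qquad[g]\lesssim\|\nabla g\|_Z,\qquad
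\|g\tilde g\|_Y\lesssim(\|g\|_\infty+[g])\|\tilde g\|_Y .
\end{equation}
A symmetric vector field $v$ has mean zero on every annulus. Hence, for symmetric vector fields $v$ and symmetric scalars $g$,
\begin{equation}\label{sym}
\|v\|_\infty\lesssim\|\nabla v\|_Z,\qquad\osc_{|y|=r}g\lesssim N^{-1/2}[g].
\end{equation}

\subsection{Elliptic estimates}

\begin{lemma}\label{lem:ell}
Let $F,g,\tilde g\in Y$ and $k\in C^{1,1/2}(\partial B)$. The following problems have unique solutions in $W^{1,3/2}(B)$.
\begin{enumerate}
\item[(i)] $\Delta\psi=\dv F+g$ with $\psi_{|\partial B}=0$. Here $\|\nabla\psi\|_Y\lesssim\|F\|_Y+\|g\|_Y$. If $F=0$, then $\|\nabla^2\psi\|_Y\lesssim\|g\|_Y$.
\item[(ii)] $\dv v=g$, $\curl v=\tilde g$ with $v_r=k$ on $\partial B$, provided $\int_Bg=\oint k$. Here
\[
\|\nabla v\|_Y\lesssim\|g\|_Y+\|\tilde g\|_Y+\|k\|_{C^{1,1/2}},\qquad
\|\nabla v\|_Z\lesssim\|g\|_Z+\|\tilde g\|_Z+\|k\|_{C^1}.
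\]
\end{enumerate}
\end{lemma}

\begin{proof}
Problem (ii) splits into a Neumann and a Dirichlet problem. The $L^{3/2}$ theory gives existence and uniqueness, and the $L^4$ and Schauder estimates \cite{GT} give the bounds away from $0$.

Near $0$, the quantity to be estimated is a harmonic function plus integral operators applied to the data. The kernels are of Calder\'on--Zygmund type or have the weaker singularity $|y|^{-1}$. Consider $\lambda A$ with $\lambda\le\frac14$, and cut the data off smoothly to $\{\lambda R/8\le|y|\le2\lambda R\}$. After rescaling, this part is covered by the usual $L^4$ and $C^{1/2}$ bounds. The remaining data contribute a function that is harmonic near $\lambda A$. Its size is $\lesssim\lambda^{-1}$ times the $Z$ norm of the data, because
\[
\lambda^{-2}\int_{|y|<\lambda R}|g|+\int_{|y|>\lambda R}|y|^{-2}|g|\lesssim\lambda^{-1}\|g\|_Z.\qedhere
\]
\end{proof}

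\section{Equations}\label{sec:eq}

\subsection{Background solution}\label{sec:bg}

For $0<\vr<1$ define $R>0$ by
\begin{equation}\label{R}
R^2=\vr\,\frac{p(1)-p(\vr)}{1-\vr},\qquad\text{so that}\qquad\vr\,c(\vr)^2\le R^2\le\vr
\end{equation}
by convexity of $p$. A shock at $|\xi|=R$ joins the inner state $\rho=1$, $U=0$ to the outer state $\rho=\vr$, $U=u_-e_r$, where $u_-=R-R/\vr<0$. The inner side is subsonic. The outer side is supersonic, since $R/\vr\ge c(\vr)/\sqrt\vr$.

For $r=|\xi|>R$ put $U=\bar u(r)e_r$ and $\bar w=r-\bar u$. Then \eqref{ss} becomes
\[
\bar u'=\frac{c^2\bar u}{r(\bar w^2-c^2)},\qquad(\log\rho)'=\frac{\bar w\bar u}{r(\bar w^2-c^2)} .
\]
Both $\bar u$ and $\rho$ decrease. Hence $c\le1$ and $\bar w-c\ge d+r-R$, where $d=R/\vr-c(\vr)>0$. It follows that
\[
|(\log|\bar u|)'|\le\frac1{2r(d+r-R)},\qquad|(\log\rho)'|\le\frac{|\bar u|}{r(d+r-R)} .
\]
So the solution exists up to $r=\infty$, and it has limits $u_\infty<0$ and $\rho_\infty>0$ that depend continuously on $\vr$. With $I=\int_R^\infty\frac{dr}{r(d+r-R)}$ we have
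\[
|u_-|\le|u_\infty|\le|u_-|e^{I/2},\qquad|\log(\rho_\infty/\vr)|\le|u_\infty|I .
\]
As $\vr\to0$, $|u_-|\to\infty$. As $\vr\to1$, we have $R\to1$ and $d\ge(1-\sqrt\vr)R/\vr$, so $I\le(1+o(1))\log\frac1{1-\vr}$. This gives $u_\infty\to0$ and $\rho_\infty\to1$. Therefore the Mach number $|u_\infty|/c(\rho_\infty)$ takes every positive value. After a change of units we may assume that the given $\rho_\infty,u_\infty$ arise from some $\vr$, which we now fix.

\subsection{Supersonic region}\label{sec:ext}

Let $\tau=1/|\xi|$, $\ell=\log\rho$ and $\mathcal D=(1-\tau U_r)\partial_\tau+U_\theta\partial_\theta$. Then \eqref{ss} reads
\begin{gather*}
\mathcal D\ell-\tau\partial_\tau U_r+\partial_\theta U_\theta+U_r=0,\\
\mathcal DU_r-\tau c^2\partial_\tau\ell-U_\theta^2=0,\qquad
\mathcal DU_\theta+c^2\partial_\theta\ell+U_rU_\theta=0 .
\end{gather*}
Multiply the first equation by $c^2$. The result is a symmetric hyperbolic system on $\T$ with time $\tau$, as long as $1-\tau U_r>\tau c$. The outer background is a smooth solution with this property on $[0,\tau_1]$, for some $\tau_1>1/R$.

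By the standard stability theory for such systems \cite{Majda}, the data \eqref{data} at $\tau=0$ give, for small $\eps$, a smooth symmetric solution on $[0,\tau_1]$. In every $C^k$ it equals the background plus $\eps f^1+O(\eps^2)$, where $f^1(\tau,\theta)$ solves the linearized system with $f^1(0,\cdot)=f$.

The linearized system has coefficients independent of $\theta$. The $L^2$ energy estimate, applied forward and backward to one Fourier mode at a time, gives
\begin{equation}\label{modes}
|\hat f^1(\tau,n)|\sim|\hat f(n)|\qquad\text{uniformly in }n .
\end{equation}
The mean $z$ of the third component of $f^1$ solves $(1-\tau\bar u)z'+\bar uz=0$, so it stays positive. We multiply $f$ by a fixed constant, and $\eps$ by its inverse, so that $z(1/R)=1$. This and the change of units produce the constant $\kappa$ in the theorem.

\subsection{Change to a fixed domain and weighted unknowns}

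Write the shock as $|\xi|=R+\zeta(\theta)$. From now on $(r,\theta)$ are polar coordinates of $y\in B$. Take a smooth $\chi(r)$ that vanishes for $r\le R/2$ and equals $1$ near $R$. Set
\[
\xi=\Xi(y)=\big(1+\chi(r)\zeta(\theta)/R\big)y,\qquad J=\det\Xi',
\]
where $\Xi'$ is the Jacobian matrix.

We replace the density by a variable $s$ that runs to $-\infty$ at vacuum. For $s\le\frac14$ let
\begin{equation}\label{defs}
\rho^{\gamma-2}=1-(2-\gamma)s\quad(\gamma<2),\qquad\qquad\rho=e^s\quad(\gamma=2).
\end{equation}
Then $\rho^{-1}\nabla p=\rho\nabla s$. Extend $\ell=\log\rho=L(s)$ smoothly to $\R$ so that it is constant for $s\ge\frac12$. Then $\rho$, $L'$ and $L''$ are bounded, $L(0)=0$ and $L'(0)=1$. Let $H(s)=\int_0^se^L$, and replace $\rho^{-1}\nabla p$ by $\nabla H$ in \eqref{ss}. Section \ref{sec:vac} shows that $s\le\frac14$ for our solution, so this changes nothing in the end.

Define
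\[
u=\Xi'^{\,T}(U\circ\Xi)=\sqrt\rho\,v,\qquad
w=\Xi'^{-1}(W\circ\Xi)=(\Xi'^{\,T}\Xi')^{-1}u-\Lambda y,\qquad m=J\rho .
\]
Here $\Lambda$ is a scalar, because $\Xi$ preserves rays, and $\Lambda=1$ for $r\le R/2$. The unknown is $X=(s,v,\zeta)$, with norm
\[
\|X\|=\|s\|_{L^\infty(\partial B)}+\|\nabla s\|_Y+\|\nabla v\|_Y+\|\zeta\|_{C^{2,1/2}} .
\]
We only consider small $\|X\|$. By \eqref{basic}, the density varies slowly:
\begin{equation}\label{slow}
\ell(y)-\ell(\tilde y)\lesssim\|X\|\Big(1+\Big|\log\frac{|y|}{|\tilde y|}\Big|\Big),\qquad
|s|+|\ell|\lesssim\|X\|\Big(1+\log\frac Rr\Big).
\end{equation}

Since $(W\cdot\nabla)U=\frac12\nabla|W|^2+W+\omega W^\perp$, the equations \eqref{ss} pull back to $\cC=0$ and $\cE=0$, where
\begin{align}
\cC&=\dv(mw)+2m,\label{C}\\
\cE&=\nabla\big(H+\tfrac12|W\circ\Xi|^2-\tfrac12|\Xi|^2\big)+u+(\curl u)\,w^\perp.\label{E}
\end{align}
Also $\curl u=J\,\omega\circ\Xi$. Define remainders $g,F,\tilde g$ by
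\begin{equation}\label{rem}
\rho^{-3/2}\cC=\dv v-r\partial_rs-g,\qquad
\rho^{-1}\cE=\nabla s-r\partial_rv-F,\qquad
\rho^{-1/2}\curl u=\curl v+\tilde g .
\end{equation}
We claim that
\begin{equation}\label{quad}
\|g\|_Y+\|F\|_Y+\|\tilde g\|_Y\lesssim\|X\|^2 .
\end{equation}
Away from $0$, the remainders are smooth functions of $y,s,v,\nabla s,\nabla v,\zeta,\zeta',\zeta''$ that vanish to second order. There is no linear term in $\zeta$, because $s=0$, $v=0$ solves the equations for every $\zeta$. For $r\le R/2$ we compute
\begin{align}
g&=-\tfrac32v\cdot\nabla\ell+(\rho^{-1/2}L'(s)-1)\,y\cdot\nabla s,\qquad\qquad
\tilde g=\tfrac12v\cdot\nabla^\perp\ell,\notag\\
F&=-(v\cdot\nabla)v+(\rho^{-1/2}-1)(y\cdot\nabla)v-\tfrac12\big((v-\rho^{-1/2}y)\cdot\nabla\ell\big)v .\label{F}
\end{align}
By \eqref{slow}, $|\rho^{-1/2}-1|+|L'(s)-1|\lesssim\|X\|r^{-1/4}$. So every coefficient of $\nabla s$ or $\nabla v$ in these formulas has $\|\cdot\|_\infty+[\,\cdot\,]\lesssim\|X\|$. Now \eqref{basic} gives \eqref{quad}.

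\subsection{Shock relations}

The Rankine--Hugoniot relations say that $\rho W_n$, $\rho W_n^2+p$ and the tangential velocity are continuous, where $W_n$ is the normal component. The map $(\rho,W_n)\mapsto(\rho W_n,\rho W_n^2+p)$ is a local diffeomorphism at non-sonic states. So the relations determine $(s,v)$ on $\partial B$ as a smooth function of $\zeta$, $\zeta'$ and the outer state at the shock.

Along the outer background, $(\rho\bar w)'=2\rho-\rho\bar w/r$ and $(\rho\bar w^2+p)'=3\rho\bar w-\rho\bar w^2/r$. On the inner side, $\rho=1+s$ and $-W_n=R+\zeta-v_r$ to first order. For $\eps=0$ the linearized relations are therefore
\[
\zeta-v_r+Rs=(2\vr-1)\zeta,\qquad
2R(2\vr-1)\zeta+(1-R^2)s=(3R-R/\vr)\zeta,\qquad
v_\theta=u_-\zeta'/R .
\]
Solving them, we write the exact relations as
\begin{equation}\label{RH}
s=a_0\zeta+k_0,\qquad v_r=a_1\zeta+k_1,\qquad v_\theta=-a_2\zeta'+k_2\qquad\text{on }\partial B,
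\end{equation}
where
\[
a_2=\frac{1-\vr}\vr,\qquad a_0=\frac{R(4\vr-1)}{1-R^2}\,a_2,\qquad a_1=Ra_0+2\vr a_2 .
\]
The vector $k=(k_0,k_1,k_2)$ depends on $\zeta$ and $\eps$. If $\|\zeta\|_{C^{2,1/2}}=O(\eps)$, then
\begin{equation}\label{k}
k=\eps k^1+O(\eps^2)\quad\text{in }C^{1,1/2}(\T).
\end{equation}
Here $k^1$ is obtained from $f^1(1/R,\cdot)$ by a constant invertible matrix that leaves the third component unchanged. By Section \ref{sec:ext},
\begin{equation}\label{k1}
\hat k^1_2(0)=1,\qquad\sum(1+|n|)|\hat k^1(n)|\lesssim K .
\end{equation}

\section{Linearization}\label{sec:lin}

\subsection{Pressure and shock}

Regard $F,g,k$ as given. We eliminate $v$ from $\dv v=r\partial_rs+g$, $\nabla s-r\partial_rv=F$ and \eqref{RH}. Abbreviate
\[
D=r\partial_rs+g,\qquad V_r=a_1\zeta+k_1,\qquad V_\theta=-a_2\zeta'+k_2 .
\]
For any field $v$ we have the identities
\begin{gather}
\dv(r\partial_rv)=\dv(y\dv v)-\dv v,\label{id1}\\
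r\dv v=r\partial_rv_r+v_r+\partial_\theta v_\theta,\qquad
r\curl v=r\partial_rv_\theta+v_\theta-\partial_\theta v_r .\label{id2}
\end{gather}
They lead to the following problem for $(s,\zeta)$:
\begin{align}
\dv(\nabla s-F-yD)+D&=0&&\text{in the sense of distributions in }B,\label{L1}\\
s&=a_0\zeta+k_0&&\text{on }\partial B,\label{L2}\\
\partial_rs-F_r-RD+V_r+V_\theta'&=0&&\text{on }\partial B.\label{L3}
\end{align}
They also predict the value of $R\curl v$ on $\partial B$, namely
\begin{equation}\label{Om}
\Omega:=R^{-1}\partial_\theta s-F_\theta+V_\theta-V_r' .
\end{equation}
Integrating \eqref{L1} over $B$ and using \eqref{L3} gives
\begin{equation}\label{compat}
\int_BD=\oint_{\partial B}V_r .
\end{equation}

\subsection{Fourier transform and inversion}

\begin{lemma}\label{lem:lin}
For symmetric $F,g\in Y$ and $k\in C^{1,1/2}$, the problem \eqref{L1}--\eqref{L3} has a unique symmetric solution with $\nabla s\in Y$ and $\zeta\in C^{2,1/2}$. It satisfies
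\[
\|s\|_{L^\infty(\partial B)}+\|\nabla s\|_Y+\|\zeta\|_{C^{2,1/2}}+\|V\|_{C^{1,1/2}}+\|\Omega\|_{C^{1/2}}
\lesssim\|F\|_Y+\|g\|_Y+\|k\|_{C^{1,1/2}} .
\]
If $F=0$ and $g=0$, then $\hat\Omega(0)=\hat k_2(0)$ and
\[
\|\nabla s\|_\infty+\|V\|_{C^1}+\|\Omega\|_\infty\lesssim\sum(1+|n|)|\hat k(n)| .
\]
\end{lemma}

\begin{proof}
The operator acting on $s$ in \eqref{L1} is
\[
\Delta-(r\partial_r+1)r\partial_r=r^{-2}\big((\sqrt{1-r^2}\,r\partial_r)^2+\partial_\theta^2\big).
\]
In the variable $z=y/(1+\sqrt{1-r^2})$ it is a smooth positive multiple of $\Delta_z$. This is Busemann's transformation, used for shocks by Lighthill \cite{Light}. It is a smooth radial diffeomorphism of $\overline B$ onto a disc, so it preserves our spaces.

Write $s=s_F+s_0$. Here $s_F$ solves \eqref{L1} with zero boundary values and is estimated by Lemma \ref{lem:ell}(i). The function $s_0$ is harmonic in $z$ and has the boundary values \eqref{L2}. On $\partial B$ we have $(1-R^2)\partial_rs_0=\sigma|\partial_\theta|s_0$, with $\sigma=\sqrt{1-R^2}/R$. So \eqref{L3} becomes
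\begin{equation}\label{zeta}
S\zeta=Rg+F_r-(1-R^2)\partial_rs_F-\sigma|\partial_\theta|k_0-k_1-k_2',
\end{equation}
where $S$ has the symbol
\[
S(n)=a_2n^2+\sigma a_0|n|+a_1
=a_2\Big(n^2+\frac{4\vr-1}{\sqrt{1-R^2}}|n|+\frac{2\vr+R^2(2\vr-1)}{1-R^2}\Big).
\]
By \eqref{R}, the last fraction is at least $\vr$. The coefficient of $|n|$ in the bracket is negative only if $\vr<\frac14$. In that case $R^2<\frac14$, and the coefficient exceeds $-2/\sqrt3$. Hence $S(n)\sim1+n^2$ for $|n|\ne1$.

Thus $S$ is injective on functions without the modes $\pm1$, and it is a compact perturbation of $a_2(1-\partial_\theta^2)$. So it is an isomorphism from $C^{2,1/2}$ to $C^{1/2}$ on these functions. They include the symmetric functions for every $N\ge2$. The right side of \eqref{zeta} is in $C^{1/2}$, and the first assertion follows.

If $F=0$ and $g=0$, then \eqref{zeta} gives $\hat\zeta(n)\lesssim|\hat k(n)|/(1+|n|)$. The coefficients of $s_{|\partial B}$ and $V$ are then $\lesssim|\hat k(n)|$. This and \eqref{Om} give the second assertion.
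\end{proof}

Let $(s^1,\zeta^1,V^1,\Omega^1)$ be the solution for $F=0$, $g=0$, $k=k^1$. By \eqref{k1},
\begin{equation}\label{first}
\hat\Omega^1(0)=1,\qquad\|\nabla s^1\|_\infty+\|V^1\|_{C^1}+\|\Omega^1\|_\infty\lesssim K .
\end{equation}
The function $\Omega$ in the theorem is $\Omega^1$.

\section{Pseudo-streamline coordinates}\label{sec:coord}

\subsection{The admissible set}

Let $A_1=C_1K$ and $A_2=C_2\|k^1\|_{C^{1,1/2}}$. The constants $C_1,C_2\ge1$ are fixed in Section \ref{sec:ex}, and the constants in $\lesssim$ do not depend on them. Let $\cS$ be the set of symmetric $X$ with
\begin{gather}
\|X\|\le A_2\eps,\qquad\|\nabla v\|_Z\le A_1\eps,\label{S1}\\
|\av{v_\theta}-\eps|\le\eps/2\ \text{ on every circle},\qquad\|\dv v-r\partial_rs\|_Y\le\eps^{3/2}.\label{S2}
\end{gather}
This set is convex. For large $C_1,C_2$ it contains $(0,\eps e_\theta,0)$. Put
\[
\delta=A_1N^{-1/2}.
\]
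Since $A_1\delta\le C_1^2C_*^{-1/2}$, we can make $A_1\delta$, and hence $K\delta$ and $\delta$, as small as we like by choosing $C_*$ after $C_1$. Throughout this section $X\in\cS$, and all estimates are uniform in $X$.

\subsection{Restoring conservation of mass}

An element of $\cS$ need not satisfy $\cC=0$, so we correct its pseudo-velocity. By \eqref{rem}, \eqref{quad} and \eqref{S2}, $\|\rho^{-3/2}\cC\|_Y=O(\eps^{3/2})$. Solve
\[
\Delta\psi+\tfrac32\nabla\ell\cdot\nabla\psi=\rho^{-3/2}\cC,\qquad\psi_{|\partial B}=0 .
\]
For symmetric $\psi$, \eqref{basic} and \eqref{sym} give $\|\nabla\ell\cdot\nabla\psi\|_Y=O(\eps)\|\nabla^2\psi\|_Y$. So Lemma \ref{lem:ell}(i) and a Neumann series give a unique symmetric solution with $\|\nabla^2\psi\|_Y=O(\eps^{3/2})$. The field
\[
b:=w-J^{-1}\sqrt\rho\,\nabla\psi=\sqrt\rho\,\tilde v-\Lambda y
\]
then satisfies
\begin{equation}\label{mass}
\dv(mb)=-2m,\qquad\|\nabla(\tilde v-v)\|_Y=O(\eps^{3/2}),\qquad\Lambda=1+O(\eps).
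\end{equation}
If $\cC=0$, then $b=w$. Since $mb$ is bounded, the origin contributes nothing when we apply the divergence theorem to it.

By \eqref{sym} and \eqref{S1}, both $\tilde v_r$ and $\tilde v_\theta$ oscillate by $\lesssim\delta\eps$ on each circle. With \eqref{S2} this gives
\begin{equation}\label{bth}
b_\theta=\sqrt\rho\,\tilde v_\theta,\qquad\eps/4\le\tilde v_\theta\le2\eps,\qquad[\tilde v_\theta]\lesssim A_1\eps .
\end{equation}
By \eqref{slow}, $\int_{|y|<r}m=\pi r^2m\,(1+O(\eps))$, with $m$ on the right evaluated anywhere on the circle $|y|=r$. So by \eqref{mass}, the $m$-weighted mean of $b_r$ on that circle is $-r(1+O(\eps))$. Adding the oscillation of $b_r$, we get
\begin{equation}\label{br}
|b_r+r|\le C\delta\eps\sqrt\rho+O(\eps)r .
\end{equation}
We use \eqref{br} where $r\ge\eps\sqrt\rho$ and \eqref{bth} elsewhere, and find
\begin{equation}\label{bsize}
r\lesssim|b|\lesssim1,\qquad|\nabla b|\lesssim r^{-3}.
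\end{equation}
The last bound holds because $\|\nabla s\|_Y+\|\nabla\tilde v\|_Y=O(\eps)\le1$.

\subsection{Flow time}

The field $b$ is $C^1$ on $\dot B$ and points inward on $\partial B$. Let $P(T,\phi)$ be its integral curve that starts at $T=0$ from the point of $\partial B$ with angle $\phi$.

\begin{lemma}\label{lem:time}
The map $P$ is a $C^1$ diffeomorphism of $[0,\infty)\times\T$ onto $\dot B$, and
\begin{equation}\label{time}
T+\log\frac{r\sqrt\rho}R\lesssim\delta .
\end{equation}
\end{lemma}

\begin{proof}
\emph{The region $r\ge\eps$.} Here $\ell=O(\eps|\log\eps|)$. By \eqref{br},
\[
|1+b_r/r|\le C\delta\eps/r+O(\eps)\le\tfrac12 .
\]
So integral curves cross this region with $d\log r/dT\le-\frac12$ and do not return. Along them $T+\log r$ varies by at most
\[
2\int_\eps^R\Big(\frac{C\delta\eps}r+O(\eps)\Big)\frac{dr}r\lesssim\delta .
\]
This proves \eqref{time} for $r\ge\eps$.

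\emph{The region $r\le\eps$.} Here $m=\rho$, and $\rho\gtrsim r/\eps$ by \eqref{slow}. Hence
\[
\eta:=\frac r{\eps\sqrt\rho}\qquad\text{satisfies}\qquad r/\eps\lesssim\eta\lesssim(r/\eps)^{1/2}.
\]
By \eqref{bth} an integral curve is a graph $r=r(\theta)$, with
\[
\frac{dT}{d\theta}=\frac r{b_\theta}\sim\eta,\qquad
\frac{d\log r}{d\theta}=\frac{b_r}{b_\theta}\lesssim\eta+\delta\lesssim1 .
\]
In particular it continues for all larger $\theta$. Consider the mass under one period of the curve,
\[
M(\theta)=\int_\theta^{\theta+\vartheta}\!\!\int_0^{r(\theta')}\rho\,r'\,dr'\,d\theta' .
\]
Over one period $\log r$ changes by $\lesssim1/N$. So \eqref{slow} gives
\begin{equation}\label{M}
\log\frac{NM}{\pi\rho r^2}\lesssim\delta,
\end{equation}
with $\rho$ and $r$ evaluated on the curve at angle $\theta$.

Apply the divergence theorem to $\rho b$ on this sector. No flux crosses the curved side. By symmetry the fluxes through the two straight sides cancel, except for the gap between $r(\theta+\vartheta)$ and $r(\theta)$. The same cancellation occurs when we differentiate $M$. Thus
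\begin{equation}\label{key}
2M=\int_{r(\theta+\vartheta)}^{r(\theta)}\rho\,b_\theta\,dr',\qquad
-\frac{dM}{d\theta}=\int_{r(\theta+\vartheta)}^{r(\theta)}\rho\,r'\,dr',
\end{equation}
with both integrands taken on the ray of angle $\theta$. The first identity, with \eqref{bth} and \eqref{M}, shows that
\begin{equation}\label{gap}
0<\log\frac{r(\theta)}{r(\theta+\vartheta)}\lesssim\frac\eta N .
\end{equation}

The quotient of the two identities shows that $-\frac12\,d\log M/d\theta$ is a weighted average of $r'/b_\theta$ over the gap. On the other hand, $dT/d\theta$ is the value of $r'/b_\theta$ at the outer end of the gap. By \eqref{bth}, $[\log(r/b_\theta)]\lesssim A_1$. So by \eqref{gap}, the relative oscillation of $r'/b_\theta$ over the gap is $\lesssim A_1(\eta/N)^{1/2}=\delta\eta^{1/2}$. We conclude that
\begin{equation}\label{adia}
-\frac{d\log M}{d\theta}\sim\eta,\qquad
\frac d{d\theta}\big(T+\tfrac12\log M\big)\lesssim\delta\eta^{1/2}\Big|\frac{d\log M}{d\theta}\Big| .
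\end{equation}

By \eqref{M}, $\eta$ is bounded below as long as $M$ is. So the first relation in \eqref{adia} forces $M\to0$, and hence $r\to0$, as $\theta\to\infty$. Since $M$ is bounded above in this region, the same relation shows that the curve through any point with $0<r<\eps$ reaches $r=\eps$ after a finite backward angle. So every point of $\dot B$ lies on a curve that starts on $\partial B$.

Let $M_0$ be the value of $M$ where the curve crosses $r=\eps$. By \eqref{M}, $M/M_0\sim\rho r^2/\eps^2\gtrsim(r/\eps)^3$, so $\eta^{1/2}\lesssim(M/M_0)^{1/12}$. By \eqref{adia}, the total variation of $T+\frac12\log M$ along the rest of the curve is
\[
\lesssim\delta\int_0^1x^{1/12}\,\frac{dx}x\lesssim\delta .
\]
Together with \eqref{M} this proves \eqref{time}, and it shows that $T\to\infty$. Finally, $P$ is the flow of a $C^1$ field from a transversal curve that each orbit meets once, so it is a diffeomorphism.
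\end{proof}

From now on we regard $T$ and $\phi$ as functions on $\dot B$. Combining \eqref{time} and \eqref{slow}, we get for two points on the same integral curve, at times $T'\le T$,
\begin{equation}\label{along}
\frac{r(T)}{r(T')}\lesssim e^{-(T-T')/2},\qquad
\log\frac{\rho(T)}{\rho(T')}=O(\eps)(1+T-T').
\end{equation}

\subsection{Vorticity}

By \eqref{mass} and Liouville's formula,
\begin{equation}\label{jac}
m\,dy=j(\phi)e^{-2T}dT\,d\phi,\qquad j=-R\,(mb_r)_{|\partial B}=R^2+O(\eps).
\end{equation}

\begin{lemma}\label{lem:vort}
For symmetric $q\in C^{1/2}(\T)$, the function $\varpi=m\,e^Tq(\phi)$ has these properties.
\begin{enumerate}
\item[(i)] $\dv(\varpi b)+\varpi=0$ in the sense of distributions in $B$, including the origin.
\item[(ii)] $\|\rho^{-1/2}\varpi\|_Z\lesssim\|q\|_\infty$ and $\|\rho^{-1/2}\varpi\|_Y\lesssim\|q\|_{C^{1/2}}$.
\item[(iii)] For $0<r\le R$, $\displaystyle\ \frac1{2\pi r}\int_{|y|<r}\rho^{-1/2}\varpi-R\hat q(0)\lesssim\delta\|q\|_\infty$.
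\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{time}, $\rho^{-1/2}\varpi=J\sqrt\rho\,e^Tq\lesssim\|q\|_\infty/r$. This is the first bound in (ii).

(i) By \eqref{jac}, $\varpi\,dy=qj\,e^{-T}dT\,d\phi$. So for $\Theta\in C_c^\infty(B)$,
\[
\int\varpi(b\cdot\nabla\Theta-\Theta)\,dy=\iint qj\,\partial_T\big(e^{-T}\Theta\circ P\big)\,dT\,d\phi=0 .
\]

(ii) Decompose $\partial_\phi P=\alpha b+\nu b^\perp/|b|^2$. Then $|\nu|$ is the Jacobian of $P$, so $|\nu|\sim r^2$ by \eqref{jac} and \eqref{time}. Let $b'$ be the Jacobian matrix of $b$. Both $b\circ P$ and $\partial_\phi P$ solve the variational equation $\partial_Tz=b'z$. Differentiating $\alpha=b\cdot\partial_\phi P/|b|^2$ and using \eqref{bsize} gives
\[
\partial_T\alpha=\nu\,|b|^{-4}\,b\cdot(b'+b'^{\,T})b^\perp\lesssim r^{-3}.
\]
At $T=0$ we have $\alpha\lesssim1$, so \eqref{along} yields $\alpha\lesssim r^{-3}$. Inverting the Jacobian matrix of $P$, we find
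\[
|\nabla\phi|=\frac{|b|}{|\nu|}\lesssim r^{-2},\qquad
|\nabla T|\le\frac1{|b|}+\frac{|\alpha||b|}{|\nu|}\lesssim r^{-5}.
\]
On $A$, the rescaled function $T_\lambda$ has oscillation $\lesssim1$ by \eqref{time}, and gradient $\lesssim\lambda^{-4}$. So its $C^{1/2}$ seminorm is $\lesssim\lambda^{-2}$. The seminorm of $q(\phi_\lambda)$ is $\lesssim\lambda^{-1/2}\|q\|_{C^{1/2}}$. Hence $\|(\rho^{-1/2}\varpi)_\lambda\|_{C^{1/2}(A)}\lesssim\lambda^{-3}\|q\|_{C^{1/2}}$.

(iii) Let $\rho_r$ be the density at some point of the circle $|y|=r$. By \eqref{slow}, $|1-\sqrt{\rho/\rho_r}|=O(\eps)(r/|y|)^{1/2}$ for $|y|<r$. So we may replace $\rho^{-1/2}$ by $\rho_r^{-1/2}$ in the integral, at a cost of $O(\eps)r\|q\|_\infty$.

Define $T_r$ by $e^{-T_r}=r\sqrt{\rho_r}/R$. By \eqref{time} and \eqref{slow}, we have $T\ge T_r-C\delta$ where $|y|<r$, and $T\le T_r+C\delta$ where $|y|\ge r$. Also $T_r\ge-C\delta$. Therefore
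\[
\int_{|y|<r}\varpi-e^{-T_r}\int_\T qj\,d\phi\lesssim\delta\,e^{-T_r}\|q\|_\infty .
\]
Since $j=R^2+O(\eps)$, this proves (iii).
\end{proof}

\section{Existence}\label{sec:ex}

\subsection{The iteration}

Given $X\in\cS$, we compute $F,g,\tilde g,k,\rho,m,b$ from it and define $X^*=(s^*,v^*,\zeta^*)$ in three steps.

First, let $(s^*,\zeta^*)$ solve \eqref{L1}--\eqref{L3}, with associated functions $D^*,V^*,\Omega^*$. By Lemma \ref{lem:lin}, \eqref{quad} and \eqref{k},
\begin{equation}\label{step1}
(s^*,\zeta^*,V^*,\Omega^*)=\eps(s^1,\zeta^1,V^1,\Omega^1)+O(\eps^2)
\end{equation}
in the norms of that lemma.

Second, let $\varpi$ be given by Lemma \ref{lem:vort} with
\begin{equation}\label{q}
q=\Big(\frac{\sqrt\rho}m\Big(\frac{\Omega^*}R+\tilde g\Big)\Big)_{|\partial B}
=\frac{\eps\,\Omega^1}R+O(\eps^2)\quad\text{in }C^{1/2}(\T).
\end{equation}

Third, let $v^*$ solve
\begin{equation}\label{step3}
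\dv v^*=D^*,\qquad\curl v^*=\rho^{-1/2}\varpi-\tilde g,\qquad v_r^*=V_r^*\ \text{ on }\partial B .
\end{equation}
This is possible by \eqref{compat} and Lemma \ref{lem:ell}(ii). The uniqueness in each step shows that $X^*$ is symmetric.

\subsection{Fixed point}

Lemma \ref{lem:ell}(ii) and Lemma \ref{lem:vort}(ii), with \eqref{first}, \eqref{step1} and \eqref{q}, give
\[
\|\nabla v^*\|_Z\le CK\eps+O(\eps^2),\qquad\|X^*\|\le C\|k^1\|_{C^{1,1/2}}\,\eps+O(\eps^2).
\]
Here $C$ does not depend on $C_1$ or $C_2$. We fix $C_1,C_2\ge2C$, large enough also for $\cS$ to be nonempty, and then we fix $C_*$. For small $\eps$, $X^*$ satisfies \eqref{S1}.

Next, $\dv v^*-r\partial_rs^*=g$ is $O(\eps^2)$ in $Y$. By Stokes' theorem, Lemma \ref{lem:vort}(iii) and $\hat\Omega^1(0)=1$,
\[
|\av{v_\theta^*}-\eps|\le CK\delta\eps+O(\eps^2)\le\eps/2 .
\]
So $X^*$ satisfies \eqref{S2}, and $X^*\in\cS$.

Give $\cS$ the topology in which $(s,v)$ converges in $C^1$ on compact subsets of $\dot B$ and $\zeta$ converges in $C^2$. By the Arzel\`a--Ascoli theorem, $\cS$ is compact.

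To check continuity, let $X_i\to X$ in $\cS$. The corresponding $F,g,\tilde g,\cC$ converge locally uniformly. They are bounded in $L^{7/4}$, so they converge in $L^{3/2}$. The solutions $s^*,\zeta^*,\psi$ obey uniform local H\"older bounds, and every limit point solves the uniquely solvable limit problem. Hence they converge. So $b$ converges in $C^1_{\rm loc}(\dot B)$, and $T,\phi,\varpi$ converge locally uniformly. The same argument applied to \eqref{step3} gives the convergence of $v^*$.

The Schauder--Tychonoff theorem now provides $X\in\cS$ with $X^*=X$. We fix this $X$ and drop the stars.

\section{Euler solution}

\subsection{Classical solution}

At the fixed point $\dv v=r\partial_rs+g$, so $\cC=0$ by \eqref{rem}. Thus $b=w$. The first two shock relations in \eqref{RH} hold by \eqref{L2} and \eqref{step3}. It remains to prove that
\[
E:=\rho^{-1}\cE=\nabla s-r\partial_rv-F\in Y\qquad\text{and}\qquad\mu:=(v_\theta)_{|\partial B}-V_\theta\in C^1(\T)
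\]
both vanish.

By \eqref{id1} and \eqref{L1}, $\dv E=0$ in $B$. In particular $\av{E_r}=0$ on every circle. By \eqref{step3} and \eqref{rem}, $\curl u=\varpi$. So \eqref{E} and Lemma \ref{lem:vort}(i) give
\[
\curl\cE=\varpi+\dv(\varpi w)=0\quad\text{in }B .
\]
Hence $\rho E=\nabla\Pi$ for some $\Pi\in C^1(\dot B)$.

On $\partial B$ we have $v_r=V_r$ and $\dv v=D$, and $R\curl v=\Omega$ by \eqref{q}. Inserting these in \eqref{id2} and comparing with \eqref{L3} and \eqref{Om}, we obtain
\begin{equation}\label{Ebd}
E_r=\mu',\qquad E_\theta=\mu\qquad\text{on }\partial B .
\end{equation}
Since $\partial_\theta\Pi=r\rho E_\theta$, it follows that
\[
\oint_{\partial B}\Pi E_r=-R^2\int_\T\rho\mu^2\,d\theta\le0 .
\]

Let $I(r)=\int_{r<|y|<R}\rho|E|^2$. Integrate by parts, and then use the Poincar\'e inequality on the circle, where $\rho$ is nearly constant:
\[
I(r)\le-\oint_{|y|=r}(\Pi-\av\Pi)E_r\le Cr\oint_{|y|=r}\rho|E|^2=-CrI'(r).
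\]
So $r^{1/C}I(r)$ is nonincreasing in $r$. It tends to $0$ as $r\to0$, because $E\in Z$ gives $I(r)=O(1+\log(R/r))$. Therefore $I\equiv0$. This proves $E=0$, and then $\mu=0$ by \eqref{Ebd}.

\subsection{Vacuum at the center}\label{sec:vac}

For $r\le R/2$, the radial component of $E=0$ reads, by \eqref{F},
\[
\partial_rs=\frac{v_\theta^2}r-v_r\partial_rv_r-\frac{v_\theta\partial_\theta v_r}r+Q,\qquad
Q\lesssim r\rho^{-1/2}\big(|\nabla v|+|v||\nabla s|\big)+|v|^2|\nabla s| .
\]
We average in $\theta$ and integrate from $r/2$ to $r$.

By \eqref{bth}, the first term contributes an amount $\sim\eps^2$. In the second term, \eqref{br} gives $|v_r|\le C\delta\eps+O(\eps)r^{1/2}$. In the third term we may replace $v_\theta$ by $v_\theta-\av{v_\theta}$, which is $\lesssim\delta\eps$. So by \eqref{S1}, these two terms together contribute at most $CA_1\delta\eps^2+O(\eps^2)r^{1/2}$. Finally, $Q$ contributes $O(\eps)r^{1/2}+O(\eps^3)$.

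Recall that $A_1\delta$ is small, and that $s$ oscillates by $O(\eps)$ on each dyadic annulus. Summing over these annuli gives
\begin{equation}\label{s}
C^{-1}\eps^2\log\frac Rr-O(\eps)\le-s\le C\eps^2\log\frac Rr+O(\eps).
\end{equation}
In particular $s\le\frac14$. So \eqref{defs} is in force everywhere, and we have solved \eqref{ss} with the true pressure law.

The density estimates in (b) follow from \eqref{s}. The estimate $|U|\sim\eps\sqrt\rho$ follows from \eqref{bth} and the bound on $v_r$. Inside the shock, \eqref{slow} gives
\[
\frac{|W|}c\le|\xi|\rho^{(1-\gamma)/2}+O(\eps)\rho^{(2-\gamma)/2}\le R+O(\eps)<1 .
\]
This completes (a).

Near the center, $|\nabla U|\lesssim\sqrt\rho\,(|\nabla v|+|v||\nabla s|)$. So $\nabla U$ is square integrable if the values of $\rho$ on the dyadic annuli are summable. By \eqref{s} this holds for $\gamma>1$. On the other hand, \eqref{jac} gives $\omega^2\rho^{-1}d\xi=q^2j\,dT\,d\phi$, whose integral is infinite. This proves Remark \ref{rem:H1}.

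\subsection{Entropy solution on the whole plane}

Use the solution of Section \ref{sec:ext} outside the shock and the one just found inside, and evaluate at $\xi=x/t$. The resulting $(\rho,\vec v)$ is bounded. It is a classical solution away from the shock and from the axis $x=0$, and it satisfies the Rankine--Hugoniot relations.

Gas crosses the shock inward, and its density jumps from $\vr+O(\eps)$ up to $1+O(\eps)$. For a convex pressure law, such a compressive shock satisfies the energy inequality \cite{Daf}. For $x\ne0$ the data \eqref{data} are attained as $t\to0$, since then $\tau=t/|x|\to0$.

To include the axis, multiply a test function by a cutoff that vanishes for $|x|\le\lambda$ and equals $1$ for $|x|\ge2\lambda$. Mass, momentum, energy and their fluxes are bounded, so the error is $O(\lambda^{-1}\lambda^2)$, which tends to $0$. Thus $(\rho,\vec v)$ is an entropy solution on $\R^2\times[0,\infty)$.

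\section{Attainable vorticity profiles}

Let $\Omega_*$ be smooth with mean $1$, and let $N\ge2$. Solve $\Psi''+\Psi=\Omega_*(N\theta)$ for a $\frac{2\pi}N$-periodic $\Psi$, and set
\[
k^1=(0,-\Psi',\Psi).
\]
For $F=0$, $g=0$ and $k=k^1$, the pair $s=0$, $\zeta=0$ solves \eqref{L1}--\eqref{L3}, because $V_r+V_\theta'=0$. Then \eqref{Om} gives $\Omega^1=\Psi+\Psi''=\Omega_*(N\theta)$.

Since $\hat\Psi(n)=\hat\Omega^1(n)/(1-n^2)$, we have $\hat k_2^1(0)=1$ and
\[
\sum(1+|n|)|\hat k^1(n)|\lesssim\sum|\hat\Omega_*(n)| .
\]
Recover $f^1(1/R,\cdot)$ from $k^1$, and solve the linearized system of Section \ref{sec:ext} back to $\tau=0$. This produces a smooth $\frac{2\pi}N$-periodic $f$ with the required mean. By \eqref{modes}, it has $K\lesssim\sum|\hat\Omega_*(n)|$, a bound independent of $N$. So $N\ge C_*K^4$ for large $N$, which proves the last assertion of the theorem.

\section{The spirals}

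\subsection{Shape}

The pseudo-streamlines are the images under $\Xi$ of the curves $P(\cdot,\phi)$. By Lemma \ref{lem:time} they foliate the punctured interior. The map $\Xi$ preserves angles about the origin and is the identity near it. By \eqref{bth} and \eqref{time},
\[
\frac{d\beta}{dT}=\frac{b_\theta}r\sim\frac{\eps\sqrt\rho}r\sim\eps\rho\,e^T .
\]
By \eqref{along}, $\rho$ varies much more slowly than $e^T$. So for $T\ge1$, integration gives $\beta\sim\eps\rho\,e^T\sim\eps\sqrt\rho/r$, and this tends to $\infty$. That is (c).

\subsection{Stratification}

Since $\omega\circ\Xi=\varpi/J=\rho\,e^Tq(\phi)$, we have
\[
\frac{|\xi|\,\omega}{\eps\sqrt\rho}=\frac{|\xi|}r\cdot\frac{r\sqrt\rho\,e^T}R\cdot\frac{Rq(\phi)}\eps .
\]
The first factor is $1+O(\eps)$. The second differs from $1$ by $\lesssim\delta$, according to \eqref{time}. The third is $\Omega^1(\phi)+O(\eps)$ by \eqref{q}. As $\|\Omega^1\|_\infty\lesssim K$ and $\delta=C_1KN^{-1/2}$, this gives (d).

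Finally, take a pseudo-streamline with label $\phi$ and the radial segment from $r(\theta+\vartheta)$ to $r(\theta)$ at angle $\theta$. By symmetry, the inner end of the segment has the label $\phi-\vartheta$. So the label runs through a full period of $\Omega^1$ along it. By \eqref{gap}, the length of the segment relative to its distance from the center tends to $0$ as $\theta\to\infty$. Across each of these ever thinner layers, the normalized vorticity therefore runs through the whole profile $\Omega^1$, up to the error in (d). This establishes Remark \ref{rem:strat} and finishes the proof of Theorem \ref{main}.

\end{document}
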